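\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The range of the Cowling--Haagerup constant}
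\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We study the best bound on the norms of left finite Schur multipliers
  which approximate the identity map of a von Neumann algebra with a
  Cartan masa. We show that every number in $[1,\infty]$ occurs as this
  bound for some II$_1$ factor. The same number is the Cowling--Haagerup
  constant of that factor, and of a finitely generated residually finite
  group. The main step is to compute the constant of an explicit
  finitely presented HNN extension of~$\bZ^m$: it is $m/(m-2)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s_intro}

A function on $\bN\times\bN$ is a Schur multiplier if entry-wise
multiplication by it maps $\B(\ell^2)$ into itself. The characteristic
functions of the squares $\{1,\dots,n\}^2$ are Schur multipliers of norm
one, and they converge pointwise to~$1$. Thus an operator on~$\ell^2$ can
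be recovered from finite portions of its matrix with no increase in norm.

If $\A$ is a Cartan masa in a separably acting von Neumann algebra~$\M$,
then by the work of J.~Feldman and C.~C.~Moore~\cite{fm} the elements
of~$\M$ are matrices indexed by a measured equivalence relation.
R.~H.~Levene, N.~Spronk, I.~G.~Todorov and L.~Turowska~\cite{lstt} used
these matrices to define the Schur multipliers of $(\M,\A)$, and proved
that they are exactly the normal $\A$-bimodule maps on~$\M$. The simplest
examples are the left finite functions, which are bounded and have
boundedly many non-zero entries in each row and column. We write
$\Lambda(\M,\A)$ for the best bound on the multiplier norms of a sequence
of left finite functions converging to~$1$. It equals~$1$ for
$\B(\ell^2)$ and for the hyperfinite II$_1$ factor. If the pair comes from
a free probability measure preserving action of a group~$\Gamma$, it is
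the constant $\Lambda(\Gamma)$ of M.~Cowling and
U.~Haagerup~\cite{ch,cz}, and $\Gamma$ is called weakly amenable when this
is finite.

The constant is known for several classes of groups; see~\cite{v} for a
survey. It is~$1$ for amenable groups, for free groups~\cite{h79} and for
groups acting properly on finite dimensional CAT(0) cube
complexes~\cite{gh,m}. It is infinite for $\bZ^2\rtimes SL_2(\bZ)$ and for
lattices in simple Lie groups of higher rank~\cite{h16}. Cowling and
Haagerup~\cite{ch} showed that it is $2n-1$ for lattices in $Sp(n,1)$ and
$21$ for lattices in $F_{4(-20)}$, and that it is multiplicative over
direct products. N.~Ozawa~\cite{o08} proved that it is finite for all
hyperbolic groups, by a method which does not give its value. To our
knowledge, every finite value computed so far, whether for a group, an
equivalence relation or a von Neumann algebra, is an odd integer, and it
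has not been known whether any value lies strictly between $1$ and~$3$.

In this paper we determine the range of the constant. For $m\ge2$, let
$G_m$ be the group with generators $a_i,s_i$ ($i\in\bZ/m\bZ$) and
relations
\begin{equation}\label{eq_pres}
  a_ia_j=a_ja_i,\qquad s_ia_is_i^{-1}=a_ia_{i+1},\qquad
  s_ia_{i+1}=a_{i+1}s_i .
\end{equation}
It is obtained by attaching a cycle of $m$ Heisenberg groups to~$\bZ^m$.
In Theorem~\ref{th_Gm} we show that
\[ \Lambda(G_m)=\frac{m}{m-2}. \]
It follows that every rational number $\lambda\ge1$ is the constant of a
finitely presented group (Corollary~\ref{c_rat}). We then prove that every
$\lambda\in[1,\infty]$ is the constant of a finitely generated residually
finite group (Theorem~\ref{th_groups}). Moreover, there is a II$_1$
factor~$\M$ with a Cartan masa~$\A$ for which $\Lambda(\M,\A)$ and the
Cowling--Haagerup constant of~$\M$ are both equal to~$\lambda$
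(Theorem~\ref{th_cartan}).

The upper estimate comes from a general result on HNN extensions
of~$\bZ^m$, Theorem~\ref{th_upper}. It shows that a function on the vertex
group which is almost invariant on each edge group gives rise to
multipliers of the whole group, with an arbitrarily small loss in norm.
The function need not be positive definite, and it is this that produces
intermediate values. The closest earlier results treat two extreme cases,
in which such values do not appear. M.~Bo\.zejko and
M.~A.~Picardello~\cite{bp} showed that amalgams of amenable groups over a
finite subgroup have constant~$1$. Y.~Cornulier and A.~Valette~\cite{cv}
showed that the constant is $1$ or~$\infty$ when all vertex and edge
groups are free abelian of the same rank. Our proof uses the radial
multipliers of trees from~\cite{h79,bp,hss}. The lower estimate uses an
equivariant factorisation as in~\cite{o12}, and the behaviour of shears
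of~$\bT^2$ which underlies the relative property~(T) of $\bZ^2$ in
$\bZ^2\rtimes SL_2(\bZ)$~\cite{b}. The passage to finitely generated
groups adapts the wreath product constructions of~\cite{nn,bz}.

\section{Weak amenability and Cartan pairs}\label{s_prel}

We begin with some facts about classical Schur multipliers. For a kernel
$k\colon X\times Y\to\mathbb C$, let $\|k\|_\fS$ be the infimum of
$\sup_x\|\xi(x)\|\,\sup_y\|\eta(y)\|$ over all Hilbert space valued maps
$\xi,\eta$ with $k(x,y)=\ip{\xi(x)}{\eta(y)}$. By Grothendieck's theorem,
this is the norm of $k$ as a Schur multiplier~\cite[Appendix~D]{bo}. The
norm is submultiplicative. It does not increase if we compose $k$ with a
map in either variable, and it is unchanged if we extend $k$ by zero to a
larger rectangle. The characteristic function of a set of the form
$\{(x,y)\colon p(x)=q(y)\}$ has norm at most~$1$.

\begin{lemma}\label{l_av}
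  Let $k_1,\dots,k_T$ be kernels on $X\times X$ and let
  $Z_1,\dots,Z_T\subseteq X$. Suppose that $\|k_n\|_\fS\le C$ and
  $\|k_n|_{Z_n\times Z_n}\|_\fS\le\gamma$ for all~$n$, and that each
  $x\in X$ lies outside at most $\ell$ of the sets~$Z_n$. Then
  \[ \Big\|\frac1T\sum_{n=1}^Tk_n\Big\|_\fS\le\gamma+2C\sqrt{\ell/T}. \]
\end{lemma}
\begin{proof}
  Split $k_n$ into its parts supported on $Z_n\times Z_n$, on
  $Z_n^c\times X$ and on $Z_n\times Z_n^c$. The average of the first parts
  has norm at most~$\gamma$. Let $C'>C$ and write
  $k_n(x,y)=\ip{\xi_n(x)}{\eta_n(y)}$, where all the vectors have norm at
  most $\sqrt{C'}$. The average of the second parts is the inner product
  of
  \[ T^{-1/2}\bigoplus_n\chi_{Z_n^c}(x)\xi_n(x)\quad\text{and}\quad
     T^{-1/2}\bigoplus_n\eta_n(y), \]
  which have norms at most $\sqrt{C'\ell/T}$ and $\sqrt{C'}$. The third
  parts are treated in the same way.
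\end{proof}

Let $E$ be a finite dimensional real normed space. We write a function
$\Phi\in C_c^\infty(E)$ as
$\Phi(u)=\int_{E^*}e^{i\theta(u)}\hat\Phi(\theta)\,d\theta$, and set
\[ \|\Phi\|_A=\int_{E^*}|\hat\Phi(\theta)|\,d\theta,\qquad
   \|\Phi\|'=\int_{E^*}\|\theta\|\,|\hat\Phi(\theta)|\,d\theta. \]
The Fourier algebra norm $\|\cdot\|_A$ is invariant under linear
isomorphisms, does not increase under restriction to a subspace, and is
multiplicative on tensor products. By a \emph{bump} on~$E$ we mean a
positive definite function $b\in C_c^\infty(E)$ with $b(0)=1$. Bumps
exist, and satisfy $\|b\|_A=1$.

\begin{lemma}\label{l_four}
  Let $\Phi\in C_c^\infty(E)$, $p,p'\colon X\to E$ and $q,q'\colon Y\to E$.
  \begin{enumerate}
  \item The kernel $\Phi(p(x)+q(y))$ has norm at most $\|\Phi\|_A$.
  \item If $p'$ and $q'$ are bounded in norm by~$r$, then the kernel
    \[ \Phi\big(p(x)+p'(x)+q(y)+q'(y)\big)-\Phi\big(p(x)+q(y)\big) \]
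    has norm at most $2r\|\Phi\|'$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The kernel $e^{i\theta(p(x))}e^{i\theta(q(y))}$ has norm~$1$, and
  \[ e^{i\theta(p'(x))}e^{i\theta(q'(y))}-1
     =(e^{i\theta(p'(x))}-1)e^{i\theta(q'(y))}+(e^{i\theta(q'(y))}-1) \]
  has norm at most $2r\|\theta\|$. Now integrate against $\hat\Phi$.
\end{proof}

\begin{definition}
  For a function $u$ on a countable group~$G$, we write $\|u\|_\fS$ for
  the norm of the kernel $u(x^{-1}y)$. The \emph{Cowling--Haagerup
  constant} $\Lambda(G)\in[1,\infty]$ is the infimum of those~$C$ for
  which there are finitely supported functions $u_n$ with
  $\|u_n\|_\fS\le C$ and $u_n\to1$ pointwise.
\end{definition}

Since $\|u\|_\fS\le\|u\|_1$, we may equally well use summable functions
here. The next three lemmas and propositions are known; we include the
short arguments.

\begin{lemma}\label{l_perm}\leavevmode
  \begin{enumerate}
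  \item If $G$ is the increasing union of subgroups $H_n$, then
    $\Lambda(G)=\sup_n\Lambda(H_n)$.
  \item $\Lambda(G\times H)=\Lambda(G)\Lambda(H)$.
  \item If $H$ is normal in $G$ and $G/H$ is amenable, then
    $\Lambda(G)=\Lambda(H)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Restricting a function to a subgroup does not increase its norm, and
  extending it by zero from a subgroup preserves its norm. This gives~(1),
  and (2) is proved in~\cite[\S1]{ch}. For~(3), let $u$ be finitely
  supported on~$H$, extended by zero, and let $F\subseteq G$ be a set of
  representatives for a F\o lner set in $G/H$. Put
  $\tilde u(g)=|F|^{-1}\sum_{a,b\in F}u(a^{-1}gb)$. In a factorisation
  of~$u$ we may assume that vectors attached to distinct cosets of~$H$ are
  orthogonal, so $\|\tilde u\|_\fS\le\|u\|_\fS$. As $u\to1$ on~$H$, we
  have $\tilde u(g)\to|gFH/H\cap FH/H|/|F|$, which is close to~$1$.
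\end{proof}

\begin{lemma}\label{l_equiv}
  Let $N$ be an amenable subgroup of~$G$, and let $\|u\|_\fS<c$. There are
  a unitary representation $\pi$ of~$N$ on a Hilbert space~$H$, and maps
  $\xi,\eta\colon G\to H$ bounded by $\sqrt c$, such that
  \[ u(x^{-1}y)=\ip{\xi(x)}{\eta(y)},\qquad \xi(ax)=\pi(a)\xi(x),\qquad
     \eta(ay)=\pi(a)\eta(y) \]
  for all $x,y\in G$ and $a\in N$.
\end{lemma}
\begin{proof}
  Take a factorisation of~$u$ by vectors bounded by $\sqrt c$. Their Gram
  matrix is a positive semidefinite kernel on $G\sqcup G$. Average it over
  left translations by~$N$ with an invariant mean. The off-diagonal blocks
  do not change and the diagonal entries remain at most~$c$. The GNS
  construction for the averaged kernel gives $\pi$, $\xi$ and~$\eta$.
\end{proof}

We turn to Cartan pairs, using the notation of~\cite{lstt}. Let
$(X,\mu,R,\sigma)$ be a Feldman--Moore relation with right counting
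measure~$\nu$ and Cartan pair $(\M,\A)$. Each element of~$\M$ has the form
$L(a)$ for a function $a$ on~$R$, its symbol. A Schur multiplier
$\varphi\in L^\infty(R,\nu)$ acts by $M(\varphi)(L(a))=L(\varphi a)$. A
bounded Borel function on~$R$ is \emph{left finite} if its support meets
each row and column in a set of uniformly bounded size. Such a function is
a Schur multiplier~\cite[Proposition~4.4]{lstt}. Every $M(\varphi)$ is
normal, and $\|M(\varphi)\|_\cb=\|M(\varphi)\|$
\cite[Theorem~4.11 and Remark~4.12]{lstt}.

\begin{definition}
  We let $\Lambda(\M,\A)$ be the infimum of those~$C$ for which there are
  left finite functions $\varphi_n$ with $\|M(\varphi_n)\|\le C$ and
  $\varphi_n\to1$ $\nu$-almost everywhere. The \emph{Cowling--Haagerup
  constant} $\Lambda_\cb(\M)$ is the infimum of those~$C$ for which the
  identity map on~$\M$ is a point-weak* limit of normal finite rank maps
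  with completely bounded norm at most~$C$.
\end{definition}

By the uniqueness of the coordinatisation~\cite{fm}, the number
$\Lambda(\M,\A)$ depends only on the Cartan pair. The two equalities below
go back to~\cite{cz} and~\cite{op}.

\begin{proposition}\label{p_cartan}
  Let $\Gamma$ be a countably infinite group, and let $(\Gamma_n)$ be a
  decreasing sequence of normal subgroups of finite index with trivial
  intersection. Let $(\M,\A)$ be the Cartan pair of the orbit relation of
  $\Gamma$ acting by translation on $X=\varprojlim\Gamma/\Gamma_n$, with
  Haar measure and the trivial cocycle. Then $\M$ is a {\rm II}$_1$ factor
  and
  \[ \Lambda(\M,\A)=\Lambda_\cb(\M)=\Lambda(\Gamma). \]
\end{proposition}
\begin{proof}
  The action is free and ergodic, so $\M=L^\infty(X)\rtimes\Gamma$ is a
  II$_1$ factor. Let $\tau$ be its trace and let $v_g$, $g\in\Gamma$, be
  the canonical unitaries.

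  If $u$ is finitely supported on~$\Gamma$, then $\varphi_u(gx,x)=u(g)$
  defines a left finite function. The norm of $L(a)$ is the essential
  supremum of the norms of the matrices obtained by restricting $a$ to the
  orbits, so $\|M(\varphi_u)\|\le\|u\|_\fS$. Hence
  $\Lambda(\M,\A)\le\Lambda(\Gamma)$. Composing $M(\varphi_u)$ with the
  conditional expectation onto $\ell^\infty(\Gamma/\Gamma_n)\rtimes\Gamma$
  gives a normal map of finite rank, so
  $\Lambda_\cb(\M)\le\Lambda(\Gamma)$ as well.

  Conversely, if $\Psi\colon\M\to\M$ is completely bounded, then
  $u(g)=\tau(\Psi(v_g)v_g^*)$ satisfies $\|u\|_\fS\le\|\Psi\|_\cb$, and
  $\Lambda(\Gamma)=\Lambda_\cb(L\Gamma)$; see~\cite[\S12.3]{bo}. Using the
  conditional expectation onto $L\Gamma$, we obtain
  $\Lambda(\Gamma)\le\Lambda_\cb(\M)$. If $\Psi=M(\varphi)$ with $\varphi$
  left finite, then $u(g)=\int\varphi(gx,x)\,d\mu(x)$. This function is
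  summable because $\varphi\in L^1(R,\nu)$. Since
  $\|\varphi\|_\infty\le\|M(\varphi)\|$, dominated convergence now gives
  $\Lambda(\Gamma)\le\Lambda(\M,\A)$.
\end{proof}

\section{Algebraic preliminaries}\label{s_alg}

In this section and the next, let $N=\bZ^m$ and $V=\bR^m$. Fix direct
summands $B_1,\dots,B_d$ of~$N$ and automorphisms $\alpha_i$ of~$B_i$, and
consider the HNN extension
\begin{equation}\label{eq_hnn}
  G=\langle N,s_1,\dots,s_d\mid s_ibs_i^{-1}=\alpha_i(b)
    \text{ for } b\in B_i\rangle .
\end{equation}
We use additive notation for computations inside~$N$. We call the elements
$s_i^{\pm1}$ \emph{letters}. For $t=s_i^{\pm1}$, put $B_t=B_i$ and
$\beta_t=\alpha_i^{\mp1}$, so that $t^{-1}bt=\beta_t(b)$ for $b\in B_t$.
Let $W_t$ be the real span of~$B_t$, and extend $\beta_t$ linearly to it.
Let $U_t=U_{t^{-1}}$ be the real span of a fixed complement of $B_t$
in~$N$. Then $V=W_t\oplus U_t$.

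A word $z_0t_1z_1\cdots t_nz_n$ with $z_j\in N$ is \emph{reduced} if there
is no~$j$ with $t_{j+1}=t_j^{-1}$ and $z_j\in B_{t_j}$. By the normal form
theorem~\cite[Chapter~IV]{ls}, every $g\in G$ is represented by a reduced
word. Two reduced words represent the same element if and only if they
have the same sequence of letters and differ by a succession of moves
\[ (z_{j-1},z_j)\mapsto(z_{j-1}+b,\ z_j-\beta_{t_j}(b)),\qquad
   b\in B_{t_j}. \]
We call $\bt=(t_1,\dots,t_n)$ the \emph{type} of~$g$, and write $|g|=n$.

\begin{definition}
  For a sequence of letters $\bt=(t_1,\dots,t_n)$, let $V_\bt$ be the
  vector space generated by $n+1$ copies $\iota_0(V),\dots,\iota_n(V)$
  of~$V$, subject to the relations
  \[ \iota_{j-1}(w)=\iota_j(\beta_{t_j}(w)),\qquad w\in W_{t_j},\quad
     1\le j\le n. \]
  If $g=z_0t_1z_1\cdots t_nz_n$ is reduced, we put
  $[g]=\sum_j\iota_j(z_j)\in V_\bt$.
\end{definition}

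By the normal form theorem, $[g]$ is well defined. We fix a norm on~$V$,
and a norm on each $V_\bt$ for which the maps $\iota_j$ are contractive.

\begin{lemma}\label{l_lin}
  Let $\bt=(t_1,\dots,t_n)$.
  \begin{enumerate}
  \item Each $\iota_j$ is injective. If $n\ge1$ and
    $\bt'=(t_1,\dots,t_{n-1})$, then $V_{\bt'}$ embeds canonically in
    $V_\bt$ and $V_\bt=V_{\bt'}\oplus\iota_n(U_{t_n})$.
  \item For $1\le j\le n$, the subspaces $\sum_{a<j}\iota_a(V)$ and
    $\sum_{a\ge j}\iota_a(V)$ intersect in
    $\iota_{j-1}(W_{t_j})=\iota_j(W_{t_j})$.
  \item A bounded subset of $V_\bt$ contains $[g]$ for only finitely many
    $g$ of type~$\bt$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The space $V_\bt$ is obtained by gluing $V_{(t_1,\dots,t_{j-1})}$ to
  $V_{(t_{j+1},\dots,t_n)}$ along $W_{t_j}$. When two vector spaces are
  glued along a common subspace, both embed in the result and they meet in
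  that subspace. Statements (1) and (2) follow by induction on~$n$. Since
  each $B_t$ is a direct summand, the same construction applied to~$N$
  gives a free abelian group, which is a lattice in~$V_\bt$. An element of
  type~$\bt$ is determined by its class in this lattice, and (3) follows.
\end{proof}

\begin{lemma}\label{l_rf}
  The group $G$ is finitely presented, torsion-free and residually finite.
\end{lemma}
\begin{proof}
  The first two properties are standard for HNN extensions of~$\bZ^m$.
  Reduction modulo~$q$ maps $G$ onto the HNN extension of the finite group
  $N/qN$ over the subgroups $B_i/qB_i$. This quotient is virtually free,
  and hence residually finite. A given non-trivial reduced word remains
  reduced and non-trivial when $q$ is large.
\end{proof}

The Bass--Serre tree of~$G$ has vertex set $G/N$, and the distance from
$xN$ to $yN$ is $|x^{-1}y|$. The neighbours of $xN$ are the cosets $xztN$,
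where $t$ is a letter and $z\in N\cap U_t$, and each neighbour occurs once
in this list. Fix an end of the tree. For $x\in G$, let $t(x)$ and
$z(x)\in N\cap U_{t(x)}$ be such that $x\,z(x)\,t(x)N$ is the neighbour of
$xN$ in the direction of this end. We call $z(x)$ the \emph{step} at~$x$,
and define
\[ x_0=x,\qquad x_{i+1}=x_i\,z(x_i)\,t(x_i). \]
Thus $(x_iN)_{i\ge0}$ is the geodesic ray from $xN$ to the chosen end. We
also fix a representative of each coset, and let $\bar x\in N$ be the
coordinate of~$x$ with respect to it. If $xN=yN$, then
$x^{-1}y=\bar y-\bar x$.

Let $\Delta_{i,j}$ be the characteristic function of
$\{(x,y)\colon x_iN=y_jN\}$. For any $x$ and~$y$ there is a pair
$(i_0,j_0)$, which we call their \emph{meeting pair}, such that
$\Delta_{i,j}(x,y)=1$ if and only if $i-i_0=j-j_0\ge0$. We have
$|x^{-1}y|=i_0+j_0$.

\begin{lemma}\label{l_flow}\leavevmode
  \begin{enumerate}
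  \item If $xN=yN$, then $t(x)=t(y)$. Writing $t$ for this letter, the
    element $b=\bar y-\bar x+z(y)-z(x)$ lies in $B_t$, and
    $x_1^{-1}y_1=\beta_t(b)$.
  \item If $x$ and $y$ have meeting pair $(i_0,j_0)$, then $x^{-1}y$ has
    type
    \[ \big(t(x_0),\dots,t(x_{i_0-1}),\,
       t(y_{j_0-1})^{-1},\dots,t(y_0)^{-1}\big) \]
    and
    \[ [x^{-1}y]=\sum_{a<i_0}\iota_a(z(x_a))
       +\iota_{i_0}(\overline{y_{j_0}}-\overline{x_{i_0}})
       -\sum_{a<j_0}\iota_{i_0+j_0-a}(z(y_a)). \]
  \end{enumerate}
\end{lemma}
\begin{proof}
  Statement (1) follows from $x_1N=y_1N$ and the description of the
  neighbours of~$xN$. For~(2), expand
  $x^{-1}y=(x^{-1}x_{i_0})(x_{i_0}^{-1}y_{j_0})(y^{-1}y_{j_0})^{-1}$. The
  resulting word has $i_0+j_0=|x^{-1}y|$ letters, so it is reduced.
\end{proof}

\section{Schur multipliers of HNN extensions}\label{s_upper}

We keep the notation of Section~\ref{s_alg}. Our aim is
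Theorem~\ref{th_upper}, which bounds $\Lambda(G)$ by the Fourier algebra
norms of functions of the following kind.

\begin{definition}
  Let $\delta>0$. A function $\omega\in C_c^\infty(V)$ is
  \emph{$\delta$-compatible} if $\omega(0)=1$ and
  $\|\omega\circ\beta_t-\omega|_{W_t}\|_A\le\delta$ for every letter~$t$.
\end{definition}

The conditions for $t$ and for $t^{-1}$ are equivalent. We first extend
$\omega$ to the spaces~$V_\bt$. No control on the norms of the extensions
is needed: their effect will disappear when we average over many scales.

\begin{lemma}\label{l_ext}
  Let $\omega$ be $\delta$-compatible. For each $\bt=(t_1,\dots,t_n)$
  there is $\Phi_\bt\in C_c^\infty(V_\bt)$ with
  $\|\Phi_\bt\circ\iota_j-\omega\|_A\le j\delta$ for $0\le j\le n$. In
  particular, $\Phi_\bt(0)=1$.
\end{lemma}
\begin{proof}
  For $n=0$, take $\omega$ itself. Suppose that $\Phi'=\Phi_{\bt'}$ has
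  been constructed, where $\bt'=(t_1,\dots,t_{n-1})$. Write $W=W_{t_n}$
  and $U=U_{t_n}$, and choose a complement $U'$ of $\iota_n(W)$ in
  $V_{\bt'}$. Let $b$ and $b'$ be bumps on $U$ and~$U'$. For $u'\in U'$,
  $w\in W$ and $u\in U$, put
  \[ \Phi_\bt\big(u'+\iota_n(w+u)\big)=\Phi'(u'+\iota_nw)\,b(u)
     +b'(u')\big(\omega(w+u)-\omega(w)b(u)\big). \]
  This function is smooth and compactly supported, and it restricts to
  $\Phi'$ on $V_{\bt'}$. Moreover,
  \[ (\Phi_\bt\circ\iota_n-\omega)(w+u)
     =\big(\Phi'(\iota_{n-1}\beta_{t_n}^{-1}w)-\omega(w)\big)\,b(u), \]
  and this has norm at most $(n-1)\delta+\delta$.
\end{proof}

The next lemma is a form of the usual description of radial multipliers on
a tree~\cite{bp,hss}. We write $\|h\|_1$ for the trace norm of a
matrix~$h$.

\begin{lemma}\label{l_rad}
  Let $0<\rho<1$ and $\gamma>0$. Put $\kappa(n)=\rho^n$ for
  $0\le n\le\ell$ and $\kappa(n)=0$ for $n>\ell$, and let
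  $h(i,j)=\kappa(i+j)-\kappa(i+j+2)$ for $i,j\ge0$.
  \begin{enumerate}
  \item $\kappa(|x^{-1}y|)=\sum_{i+j\le\ell}h(i,j)\Delta_{i,j}(x,y)$.
  \item If $\ell$ is large enough, then $\|h\|_1\le1+\gamma$.
  \item For any kernel $\Omega$ on $G\times G$ and any maps
    $F_i\colon G\to G$, the kernel
    \[ \sum_{i+j\le\ell}h(i,j)\Delta_{i,j}(x,y)\,\Omega(F_i(x),F_j(y)) \]
    has norm at most $\|h\|_1\|\Omega\|_\fS$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We have $h(i,j)=0$ for $i+j>\ell$, and the sum in~(1) telescopes. The
  matrix $((1-\rho^2)\rho^{i+j})$ is a rank one projection. Its entries
  differ from those of~$h$ only when $i+j\ge\ell-1$, and then by at most
  $\rho^{i+j}$. This gives~(2). For~(3), write
  $\Omega(x,y)=\ip{\xi(x)}{\eta(y)}$. If $h$ is replaced by a rank one
  matrix $(a_i\overline{b_j})$, then the sum over all $i,j$ is the inner
  product of
  \[ \sum_ia_i\,\delta_{x_iN}\otimes\xi(F_i(x))\quad\text{and}\quad
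     \sum_jb_j\,\delta_{y_jN}\otimes\eta(F_j(y)). \]
  The terms of each sum are orthogonal, so the kernel has norm at most
  $\|a\|_2\|b\|_2\|\Omega\|_\fS$. Now apply the singular value
  decomposition of~$h$.
\end{proof}

Fix $\ell\ge1$, a $\delta$-compatible function~$\omega$, and functions
$\Phi_\bt$ as in Lemma~\ref{l_ext} for the finitely many types of length
at most~$\ell$. For the empty type, $\Phi_\bt=\omega$. Choose
$0<r_0\le1$ so that
\begin{equation}\label{eq_r0}
  2\ell r_0\|\Phi_\bt\|'\le\delta\quad\text{for all these }\bt.
\end{equation}
By Lemma~\ref{l_lin} and compactness of the supports, we can choose
$r_1>1$ with the following properties. Whenever $z\in U_t$ has norm at
least~$r_1$, and $z'$ is a vector of norm at most~$\ell$ in the
appropriate space,
\begin{enumerate}
\item[(a)] $\omega$ vanishes on $z+z'+W_t$; and
\item[(b)] if $t_j=t^{\pm1}$, then $\Phi_\bt$ vanishes on
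  $\iota_{j-1}(z)+z'+\sum_{a\ge j}\iota_a(V)$ and on
  $\iota_j(z)+z'+\sum_{a<j}\iota_a(V)$.
\end{enumerate}

Let $\eps>0$. For $g$ of type $\bt$, put $u_\eps(g)=\Phi_\bt(\eps[g])$ if
$|g|\le\ell$, and $u_\eps(g)=0$ otherwise. By Lemma~\ref{l_lin}(3),
$u_\eps$ has finite support. We will compare it with the kernel
\[ \Omega_\eps(x,y)=\Delta_{0,0}(x,y)\,\omega(\eps\bar y-\eps\bar x), \]
which has norm at most $\|\omega\|_A$ by Lemma~\ref{l_four}(1).

Call a vector $z\in N$ \emph{small} if $\eps\|z\|\le r_0$, and
\emph{large} if $\eps\|z\|\ge r_1$. Let $Z_\eps$ be the set of $x\in G$
for which each of the steps $z(x_0),\dots,z(x_{\ell-1})$ is either small
or large. For $x\in G$, let $p(x)$ be the least $a<\ell$ for which
$z(x_a)$ is not small, or $p(x)=\ell$ if there is no such~$a$. Put
\[ F_i^\eps(x)=x_{\min\{i,p(x)\}}. \]
Thus $F^\eps_i$ moves $x$ along its ray, but stops at the first step which
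is not small. For $i+j\le\ell$, let
\[ D^\eps_{i,j}(x,y)=\Delta_{i,j}(x,y)
   \Big(u_\eps(x^{-1}y)-\Omega_\eps\big(F^\eps_i(x),F^\eps_j(y)\big)\Big). \]

\begin{proposition}\label{p_comp}
  There are a constant $C$ independent of~$\eps$, and a constant $C_\ell$
  depending only on $\ell$ and~$d$, such that for all $\eps>0$ and
  $i+j\le\ell$,
  \[ \|D^\eps_{i,j}\|_\fS\le C\quad\text{and}\quad
     \|D^\eps_{i,j}|_{Z_\eps\times Z_\eps}\|_\fS\le C_\ell\,\delta. \]
\end{proposition}
\begin{proof}
  Call $(t(x_0),\dots,t(x_{\ell-1}),p(x))$ the \emph{state} of~$x$. There
  are at most $K=(\ell+1)(2d)^\ell$ states. A \emph{cell} is the set of
  all pairs $(x,y)$ with two given states and a given meeting pair
  $(i_0,j_0)$. The support of $\Delta_{i,j}$ is a disjoint union of at
  most $(\ell+1)K^2$ cells, each with $i-i_0=j-j_0\ge0$. The
  characteristic function of a cell is the restriction of
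  $\Delta_{i_0,j_0}-\Delta_{i_0-1,j_0-1}$ to a rectangle, where the second
  term is absent if $i_0=0$ or $j_0=0$. It therefore has norm at most~$2$.
  We say that a kernel has \emph{norm at most $\gamma$ on a cell} if it
  agrees there with a kernel of norm at most~$\gamma$. Its product with
  the characteristic function of the cell then has norm at most $2\gamma$.

  Fix a cell in the support of $\Delta_{i,j}$. By Lemma~\ref{l_flow}(2),
  the type $\bt$ of $x^{-1}y$ is constant on the cell, and
  \begin{equation}\label{eq_cell}
    [x^{-1}y]=P(x)+\iota_{i_0}(\overline{y_{j_0}}-\overline{x_{i_0}})+Q(y),
  \end{equation}
  where $P(x)=\sum_{a<i_0}\iota_a(z(x_a))$ and
  $Q(y)=-\sum_{a<j_0}\iota_{i_0+j_0-a}(z(y_a))$. By
  Lemma~\ref{l_four}(1), $D^\eps_{i,j}$ has norm at most
  $\|\Phi_\bt\|_A+\|\omega\|_A$ on the cell. This proves the first
  estimate.

  From now on, restrict $x$ and $y$ to $Z_\eps$. We show that
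  $D^\eps_{i,j}$ has norm at most $4\ell\delta$ on the cell, which gives
  the second estimate with $C_\ell=8\ell(\ell+1)K^2$. Let $p$ and $q$ be
  the constant values of $p(x)$ and $p(y)$ on the cell.

  Suppose first that $p<i_0$. Then $z(x_p)$ is large and the earlier steps
  are small, so
  \[ \eps[x^{-1}y]\in\iota_p(\eps z(x_p))+z'+\sum_{a>p}\iota_a(V)
     \quad\text{with }\|z'\|\le\ell. \]
  By~(b), $u_\eps(x^{-1}y)=0$. The vertex $F_i^\eps(x)N=x_pN$ is not on
  the ray from~$yN$, so $\Omega_\eps(F_i^\eps(x),F_j^\eps(y))=0$ too.
  Hence $D^\eps_{i,j}$ vanishes on the cell. The case $q<j_0$ is
  symmetric, using the second half of~(b).

  Suppose now that $p\ge i_0$ and $q\ge j_0$. For $k\ge0$, put
  \[ \omega_k(x,y)=\Omega_\eps(x_{i_0+k},y_{j_0+k}). \]
  Both $\eps P(x)$ and $\eps Q(y)$ have norm at most $\ell r_0$. By
  Lemma~\ref{l_four}(2) and~\eqref{eq_r0}, omitting them
  from~\eqref{eq_cell} changes $u_\eps(x^{-1}y)$ by a kernel of norm at
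  most~$\delta$. By Lemma~\ref{l_ext}, replacing
  $\Phi_\bt\circ\iota_{i_0}$ by~$\omega$ then makes a change of norm at
  most $\ell\delta$. So $u_\eps(x^{-1}y)-\omega_0(x,y)$ has norm at most
  $(\ell+1)\delta$ on the cell.

  Let $k^*=\min\{p-i_0,\ q-j_0,\ i-i_0\}$ and let $0\le k<k^*$. Write
  $x'=x_{i_0+k}$ and $y'=y_{j_0+k}$. The letter $t=t(x')=t(y')$ is
  constant on the cell, and the steps $z(x')$ and $z(y')$ are small. By
  Lemma~\ref{l_flow}(1),
  \[ \omega_{k+1}(x,y)=\omega(\eps\beta_t(b)),\quad\text{where }
     b=\overline{y'}-\overline{x'}+z(y')-z(x')\in B_t. \]
  By Lemma~\ref{l_four}(2), $\omega(\eps b)-\omega_k(x,y)$ has norm at
  most $\delta$ on the cell. If $\pi$ is the projection onto $W_t$
  along~$U_t$, then $b=\pi(\overline{y'})-\pi(\overline{x'})$. Hence
  Lemma~\ref{l_four}(1), applied to $\omega\circ\beta_t-\omega|_{W_t}$,
  shows that $\omega(\eps\beta_t(b))-\omega(\eps b)$ also has norm at
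  most~$\delta$ on the cell. Summing over~$k$, we see that
  $u_\eps(x^{-1}y)-\omega_{k^*}(x,y)$ has norm at most
  $(\ell+1)\delta+2\ell\delta\le4\ell\delta$ on the cell.

  It remains to check that
  $\omega_{k^*}(x,y)=\Omega_\eps(F^\eps_i(x),F^\eps_j(y))$ on the cell.
  Write $x'=x_{i_0+k^*}$ and $y'=y_{j_0+k^*}$. If $k^*=i-i_0$, or if
  $k^*=p-i_0=q-j_0$, then $F^\eps_i(x)=x'$ and $F^\eps_j(y)=y'$, and there
  is nothing to prove. Otherwise $k^*<i-i_0$, and by symmetry we may
  assume that $k^*=p-i_0<q-j_0$. Then $z(x')$ is large and $z(y')$ is
  small. By Lemma~\ref{l_flow}(1),
  \[ \overline{y'}-\overline{x'}\in z(x')-z(y')+B_{t(x')}, \]
  so $\omega_{k^*}(x,y)=0$ by~(a). On the other hand, $F^\eps_i(x)=x'$,
  while $F^\eps_j(y)N$ lies strictly beyond $y'N=x'N$ on the ray from
  $yN$. So $\Omega_\eps(F^\eps_i(x),F^\eps_j(y))=0$ as well.
\end{proof}

\begin{theorem}\label{th_upper}
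  Let $G$ be the group~\eqref{eq_hnn}. Suppose that for every $\delta>0$
  there is a $\delta$-compatible function~$\omega$ with
  $\|\omega\|_A\le c$. Then $\Lambda(G)\le c$.
\end{theorem}
\begin{proof}
  Let $\gamma>0$ and let $S\subseteq G$ be finite. By Lemma~\ref{l_rad},
  we can choose $\rho$ and then $\ell\ge1$ so that
  $\kappa(|g|)\ge1-\gamma$ for $g\in S$ and $\|h\|_1\le1+\gamma$. Next
  choose $\delta$ with $(\ell+1)^2C_\ell\,\delta\le\gamma$, and a
  $\delta$-compatible $\omega$ with $\|\omega\|_A\le c$. Let $r_0$, $r_1$
  and $C$ be as above. Put $\eps_n=(r_0/r_1)^n$, and consider the finitely
  supported functions
  \[ v_T(g)=\kappa(|g|)\,\frac1T\sum_{n=1}^Tu_{\eps_n}(g). \]
  Since $\Phi_\bt(0)=1$, we have $v_T(g)\to\kappa(|g|)$ as $T\to\infty$.

  By Lemma~\ref{l_rad}(1), the kernel $\kappa(|x^{-1}y|)u_\eps(x^{-1}y)$
  is equal to
  \[ \sum_{i+j\le\ell}h(i,j)\Delta_{i,j}(x,y)\,
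       \Omega_\eps(F_i^\eps(x),F_j^\eps(y))
     +\sum_{i+j\le\ell}h(i,j)D^\eps_{i,j}(x,y). \]
  The first sum has norm at most $(1+\gamma)c$ for every~$\eps$, by
  Lemma~\ref{l_rad}(3). For a given vector~$z$, the inequalities
  $r_0<\eps_n\|z\|<r_1$ hold for at most one~$n$. Hence each $x\in G$ lies
  outside at most $\ell$ of the sets $Z_{\eps_n}$. Since $|h(i,j)|\le1$,
  Proposition~\ref{p_comp} and Lemma~\ref{l_av} give
  \[ \|v_T\|_\fS\le(1+\gamma)c
     +(\ell+1)^2\big(C_\ell\,\delta+2C\sqrt{\ell/T}\big). \]
  For large~$T$, we therefore have $\|v_T\|_\fS\le(1+\gamma)c+2\gamma$ and
  $|v_T-1|\le2\gamma$ on~$S$. As $\gamma$ and $S$ were arbitrary,
  $\Lambda(G)\le c$.
\end{proof}

\section{A class of finitely presented groups}\label{s_Gm}

We now compute the constant of the group $G_m$ defined
by~\eqref{eq_pres}. Indices are read modulo~$m$. This group has the
form~\eqref{eq_hnn}, where $a_1,\dots,a_m$ is the standard basis of~$N$,
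the subgroup $B_i$ is generated by $a_i$ and $a_{i+1}$, and
\[ \alpha_i(ua_i+va_{i+1})=ua_i+(v+u)a_{i+1}. \]
A product of bumps is almost invariant under $\alpha_i$ if it is much
wider in the direction of $a_{i+1}$ than in the direction of~$a_i$. This
cannot happen for all~$i$ at once, but we can cancel the failures by
subtracting a single term.

\begin{proposition}\label{p_upper}
  If $m\ge3$, then $\Lambda(G_m)\le m/(m-2)$.
\end{proposition}
\begin{proof}
  Fix a bump $b$ on~$\bR$ and let $L>1$. For $q\in\bR^m$, put
  \[ \omega_q(u_1,\dots,u_m)=\prod_{i=1}^mb(L^{q_i}u_i), \]
  so that $\omega_q(0)=\|\omega_q\|_A=1$. The restriction of $\omega_q$ to
  the span $W_i$ of~$B_i$ depends only on $(q_i,q_{i+1})$. After rescaling
  the two coordinates, $\omega_q\circ\alpha_i-\omega_q|_{W_i}$ becomes
  \[ b(u)\,b(v+L^{q_{i+1}-q_i}u)-b(u)\,b(v). \]
  The group $GL_2(\bR)$ acts continuously on $L^1(\bR^2)$, so
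  \begin{equation}\label{eq_desc}
    \|\omega_q\circ\alpha_i-\omega_q|_{W_i}\|_A\to0
    \text{ as } L\to\infty,\quad\text{provided that } q_i>q_{i+1}.
  \end{equation}

  Let $q^0=(1,2,\dots,m)$, and for $1\le j\le m-1$ define $q^j$ by
  \[ q^j_{j+k}=j+1-\frac{k-1}{m-1},\qquad 1\le k\le m. \]
  Then $q^j_i>q^j_{i+1}$ for $i\ne j$, and
  $(q^j_j,q^j_{j+1})=(j,j+1)=(q^0_j,q^0_{j+1})$. Set
  \[ \omega=\frac1{m-2}\Big(\sum_{j=1}^{m-1}\omega_{q^j}-\omega_{q^0}\Big). \]
  We have $\omega(0)=1$ and $\|\omega\|_A\le m/(m-2)$. If $1\le i\le m-1$,
  then the terms $\omega_{q^i}$ and $\omega_{q^0}$ cancel on~$W_i$, and
  \eqref{eq_desc} applies to the remaining terms. If $i=m$, then
  \eqref{eq_desc} applies to every term, since $q^0_m>q^0_1$. So for any
  $\delta>0$, the function $\omega$ is $\delta$-compatible when $L$ is
  large, and Theorem~\ref{th_upper} applies.
\end{proof}

For the reverse inequality, we pass from an approximating sequence to a
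limiting configuration of vectors and operators.

\begin{lemma}\label{l_ultra}
  Let $m\ge2$ and suppose that $\Lambda(G_m)<c<\infty$. There are a
  Hilbert space~$H$, maps $\xi,\eta\colon G_m\to H$, and positive
  contractions $\Psi_{i,k}\in\B(H)$ for $i\in\bZ/m\bZ$ and $k\in\bZ$, such
  that for all $x,y\in G_m$ and all $i,j,k$,
  \begin{enumerate}
  \item $\|\xi(x)\|^2\le c$, $\|\eta(y)\|^2\le c$ and
    $\ip{\xi(x)}{\eta(y)}=1$;
  \item $\ip{\Psi_{i,j}\xi(s_i^kx)}{\eta(s_i^ky)}
         =\ip{\Psi_{i,j-k}\xi(x)}{\eta(y)}$;
  \item $\frac1K\|\sum_{k=1}^K\Psi_{i,k}\|\to0$ and
    $\frac1K\|\sum_{k=1}^K\Psi_{i,-k}\|\to0$ as $K\to\infty$; and
  \item $I\le\sum_i\Psi_{i,0}\le(m-1)I$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Choose finitely supported functions $u_n\to1$ with $\|u_n\|_\fS<c$, and
  let $\pi_n,H_n,\xi_n,\eta_n$ be given by Lemma~\ref{l_equiv} for the
  subgroup~$N$. Let $H$ be the ultraproduct of the spaces~$H_n$ along a
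  free ultrafilter, and put $\xi(x)=(\xi_n(x))$ and $\eta(y)=(\eta_n(y))$.
  Then (1) holds.

  Identify the dual of~$N$ with $\bT^m$, where $\bT=\bR/\bZ$. For a
  bounded Borel function $F$ on $\bT^m$, the spectral theorem gives
  operators $\pi_n(F)$, and we put $\Pi(F)=(\pi_n(F))\in\B(H)$. The
  complex measure $F\mapsto\ip{\pi_n(F)\xi_n(x)}{\eta_n(y)}$ has total
  variation at most~$c$, and its Fourier coefficients are
  $u_n(x^{-1}a^{-1}y)$, $a\in N$. These are finitely supported, so the
  measure is absolutely continuous. They converge to~$1$, so
  \begin{equation}\label{eq_cont}
    \ip{\Pi(F)\xi(x)}{\eta(y)}=F(0)\quad\text{if $F$ is continuous.}
  \end{equation}

  Represent points of $\bT^2$ by pairs
  $(\theta,\theta')\in[-\frac12,\frac12]^2$. Let $\zeta$ be a continuous
  function with values in $[0,1]$, supported in the open square and equal
  to~$1$ near the origin. Away from the origin, define
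  \[ \psi_0(\theta,\theta')=\frac{|\theta'|}{|\theta|+|\theta'|},\qquad
     \psi_k(\theta,\theta')=\zeta(\theta,\theta')\,
     \frac{|\theta'|}{|\theta+k\theta'|+|\theta'|}\quad(k\ne0). \]
  These functions are continuous on $\bT^2\setminus\{0\}$. Put
  $\psi_0(0)=\frac12$, and $\psi_k(0)=0$ for $k\ne0$. Let $\Psi_{i,k}$ be
  the image under~$\Pi$ of the function $\psi_k(\theta_i,\theta_{i+1})$
  on~$\bT^m$.

  For $b\in B_i$, we have
  \[ \ip{\pi_n(b)\xi_n(s_i^kx)}{\eta_n(s_i^ky)}
     =u_n(x^{-1}s_i^{-k}b^{-1}s_i^ky)
     =\ip{\pi_n(\alpha_i^{-k}b)\xi_n(x)}{\eta_n(y)}. \]
  The automorphism of $\bT^2$ dual to $\alpha_i$ is
  $S(\theta,\theta')=(\theta+\theta',\theta')$. Since a measure is
  determined by its Fourier coefficients, the left hand side of~(2) equals
  $\ip{\Pi(F)\xi(x)}{\eta(y)}$, where
  $F=(\psi_j\circ S^{-k})(\theta_i,\theta_{i+1})$. The function
  $\psi_j\circ S^{-k}-\psi_{j-k}$ is continuous away from the origin and
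  vanishes on a punctured neighbourhood of it. So (2) follows
  from~\eqref{eq_cont} and absolute continuity.

  For $k\ne0$, the function $\psi_k$ vanishes where $\theta'=0$, and
  elsewhere it is at most $(1+|\theta/\theta'+k|)^{-1}$. The sum of these
  bounds over $K$ consecutive values of~$k$ is at most
  $2\sum_{j=1}^K1/j$. This proves~(3).

  Finally, if $\sigma=\sum_i|\theta_i|>0$, then
  \[ \frac{|\theta_{i+1}|}\sigma\le\psi_0(\theta_i,\theta_{i+1})
     \le1-\frac{|\theta_i|}\sigma. \]
  Hence $1\le\sum_i\psi_0(\theta_i,\theta_{i+1})\le m-1$. This also holds
  when $\sigma=0$, and (4) follows.
\end{proof}

With the notation of Lemma~\ref{l_ultra}, let $\X$ and $\Y$ be the closed
convex hulls of $\xi(G_m)$ and $\eta(G_m)$. Then $\ip vw=1$ for all
$v\in\X$ and $w\in\Y$. Put
\[ \delta_i=\sup_{x,y\in G_m}|\ip{\Psi_{i,0}\xi(x)}{\eta(y)}|
   =\sup_{v\in\X,\ w\in\Y}|\ip{\Psi_{i,0}v}{w}|. \]
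The next lemma shows that averaging over the powers of $s_i$ removes the
contribution of $\Psi_{i,0}$, and at the same time shortens the vectors.

\begin{lemma}\label{l_short}
  For each $i$ and each $\eps>0$, there are $v_i\in\X$ and $w_i\in\Y$ such
  that
  \begin{enumerate}
  \item $\ip{\Psi_{i,0}v_i}{w}=\ip{\Psi_{i,0}v}{w_i}=0$ for all $v\in\X$
    and $w\in\Y$; and
  \item $\|v_i\|\,\|w_i\|\le c-2\delta_i+\eps$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Write $s=s_i$ and $\Psi_k=\Psi_{i,k}$. Choose $x$ and $y$ so that
  $D=\ip{\Psi_0\xi(x)}{\eta(y)}$ satisfies $|D|\ge\delta_i-\eps/2$. Let
  $\bM_k$ denote the limit of the Ces\`aro means of a bounded sequence
  indexed by $k\ge1$, along a fixed free ultrafilter. Define
  \[ v_i=\bM_k\,\xi(s^kx)\in\X,\qquad w_i=\bM_k\,\eta(s^ky)\in\Y, \]
  where the limits are weak. Since
  $\|\Psi_{\pm k}v\|^2\le\ip{\Psi_{\pm k}v}{v}$, Lemma~\ref{l_ultra}(3)
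  and the Cauchy--Schwarz inequality give
  \begin{equation}\label{eq_null}
    \bM_k\ip{\Psi_{\pm k}v}{w'_k}=0
  \end{equation}
  for every $v\in H$ and every bounded sequence $(w'_k)$ in~$H$. By
  Lemma~\ref{l_ultra}(2), for any $y'\in G_m$ we have
  \[ \ip{\Psi_0v_i}{\eta(y')}=\bM_k\ip{\Psi_{-k}\xi(x)}{\eta(s^{-k}y')}=0. \]
  In the same way, $\ip{\Psi_0\xi(x')}{w_i}=0$ for any $x'\in G_m$. This
  proves~(1).

  Let $e_k=\xi(s^kx)-v_i$ and $f_k=\eta(s^ky)-w_i$. Then
  $\ip{e_k}{f_k}=1-1-1+1=0$, and
  \[ \bM_k\|e_k\|^2=\bM_k\|\xi(s^kx)\|^2-\|v_i\|^2\le c-\|v_i\|^2,\qquad
     \bM_k\|f_k\|^2\le c-\|w_i\|^2. \]
  By Lemma~\ref{l_ultra}(2), $\ip{\Psi_k\xi(s^kx)}{\eta(s^ky)}=D$ for
  every~$k$. Using~\eqref{eq_null}, we obtain
  $D=\bM_k\ip{\Psi_ke_k}{f_k}$, and hence
  \[ 2D=\bM_k\ip{(2\Psi_k-I)e_k}{f_k}. \]
  Each $2\Psi_k-I$ is a contraction, so
  \[ 2|D|\le(c-\|v_i\|^2)^{1/2}(c-\|w_i\|^2)^{1/2}\le c-\|v_i\|\,\|w_i\|, \]
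  and (2) follows.
\end{proof}

\begin{theorem}\label{th_Gm}
  We have $\Lambda(G_m)=m/(m-2)$ for every $m\ge3$, and
  $\Lambda(G_2)=\infty$.
\end{theorem}
\begin{proof}
  By Proposition~\ref{p_upper}, it suffices to show that $m\le(m-2)c$
  whenever $m\ge2$ and $\Lambda(G_m)<c<\infty$. Choose distinct indices
  $i$ and~$j$ for which $\delta_i$ and $\delta_j$ are the two largest of
  $\delta_1,\dots,\delta_m$, and let $\delta=\min\{\delta_i,\delta_j\}$.
  Let $\eps>0$ and apply Lemma~\ref{l_short} to both indices. Then
  \[ (\|v_i\|\,\|w_j\|)(\|v_j\|\,\|w_i\|)\le(c-2\delta+\eps)^2. \]
  Interchanging $i$ and $j$ if necessary, we may assume that
  $\|v_i\|\,\|w_j\|\le c-2\delta+\eps$.

  The numbers $\ip{\Psi_{l,0}v_i}{w_j}$ vanish for $l=i$ and $l=j$, and
  have modulus at most $\delta$ for the other $m-2$ values of~$l$. By
  Lemma~\ref{l_ultra}(4), the operator $\frac m2I-\sum_l\Psi_{l,0}$ has
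  norm at most $\frac m2-1$. Since $\ip{v_i}{w_j}=1$, we conclude that
  \[ \frac m2\le\Big(\frac m2-1\Big)(c-2\delta+\eps)+(m-2)\delta
     =\frac{m-2}2\,(c+\eps). \]
  Now let $\eps\to0$.
\end{proof}

\begin{remark}
  The group $G_2$ is the semidirect product of $\bZ^2$ with a free group
  whose two generators act by elementary matrices. That it is not weakly
  amenable is a consequence of Haagerup's theorem on
  $\bZ^2\rtimes SL_2(\bZ)$~\cite{h16}; see also~\cite{o12}. The next
  values of $\Lambda(G_m)$ are $3,\ 2,\ \frac53,\ \frac32,\ \frac75,\dots$.
\end{remark}

\begin{corollary}\label{c_rat}
  Every rational number $\lambda\ge1$ is the Cowling--Haagerup constant of
  a finitely presented, torsion-free, residually finite group.
\end{corollary}
\begin{proof}
  For $\lambda=1$, take $\bZ$. Otherwise, write $\lambda=p/q$ with
  integers $p>q\ge1$. Since $\Lambda(G_{2k+2})=(k+1)/k$,
  Lemmas~\ref{l_perm}(2) and~\ref{l_rf} show that
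  $\prod_{k=q}^{p-1}G_{2k+2}$ has the required properties.
\end{proof}

\section{Cartan pairs with a prescribed constant}\label{s_range}

Since $\Lambda(G_m)$ decreases to~$1$, infinite direct sums of the groups
$G_m$ already realise every value in $(1,\infty)$. We now show that
finitely generated groups suffice.

The cyclic shift of indices is an automorphism of~$G_m$. Let
$Q_m=G_m\rtimes\bZ/m\bZ$ be the corresponding semidirect product, and let
$Q_m'$ be its commutator subgroup. The group $Q_m$ is residually finite.
It is generated by three elements, namely $a_1$, $s_1$ and the shift. By
Lemma~\ref{l_perm}(3) and Theorem~\ref{th_Gm},
\begin{equation}\label{eq_Q}
  \Lambda(Q_m')=\Lambda(Q_m)=\frac m{m-2},\qquad m\ge3.
\end{equation}

\begin{theorem}\label{th_groups}
  For every $\lambda\in[1,\infty]$ there is an infinite, finitely
  generated, residually finite group $\Gamma$ with
  $\Lambda(\Gamma)=\lambda$.
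\end{theorem}
\begin{proof}
  The groups $\bZ$ and $G_2$ deal with $\lambda=1$ and $\lambda=\infty$,
  so let $1<\lambda<\infty$. Write $c_m=\log(m/(m-2))$. We choose integers
  $m_n\ge3$ and $k_n$ by induction on $n\ge1$. Given the earlier choices,
  let $\ell_n=k_1\cdots k_{n-1}$, with $\ell_1=1$, and let
  \[ \rho_n=\log\lambda-\sum_{j<n}k_jc_{m_j}, \]
  which is positive by induction. Choose $m_n$ with
  $5\ell_nc_{m_n}<\rho_n$, and let $k_n$ be the largest integer with
  $k_nc_{m_n}<\rho_n$. Then $k_n\ge5\ell_n$ and
  $0<\rho_{n+1}\le c_{m_n}<\rho_n/5$. Hence
  \begin{equation}\label{eq_sum}
    \sum_{n=1}^\infty k_nc_{m_n}=\log\lambda.
  \end{equation}

  Consider the residually finite group
  $W=\prod_n\big(Q_{m_n}\wr\bZ/k_n\bZ\big)$. We refer to the copy of
  $Q_{m_n}$ at position $p\in\bZ/k_n\bZ$ in the $n$th factor as the
  coordinate $(n,p)$. Let $q_{0,n},q_{1,n},q_{2,n}$ generate $Q_{m_n}$.
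  For $i\in\{0,1,2\}$ and $a\in\bZ$, let $f_{i,a}\in W$ have entry
  $q_{i,n}$ in the coordinate $(n,i\ell_n+a)$ for each~$n$, and no other
  non-trivial entries. Let $\tau\in W$ be the shift by one in every
  factor, so that $\tau f_{i,a}\tau^{-1}=f_{i,a+1}$. Put
  \[ \Gamma=\langle\tau,f_{0,0},f_{1,0},f_{2,0}\rangle,\qquad
     \Gamma_0=\langle f_{i,a}\colon i\in\{0,1,2\},\ a\in\bZ\rangle. \]
  Then $\Gamma_0$ is normal in~$\Gamma$, with cyclic quotient. We claim
  that the commutator subgroup $\Gamma_0'$ is the restricted direct
  product
  \[ D=\bigoplus_n\ \bigoplus_{p\in\bZ/k_n\bZ}Q_{m_n}'. \]

  The commutator $[f_{i,a},f_{j,b}]$ is trivial in the $n$th factor unless
  $i\ne j$ and
  \begin{equation}\label{eq_cong}
    a-b\equiv(j-i)\ell_n\pmod{k_n}.
  \end{equation}
  Since $k_n\ge5\ell_n$, this congruence fails whenever $|a-b|<\ell_n$,
  and in particular for all large~$n$. So these commutators lie in~$D$. As
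  $\Gamma_0$ normalises $D$, we have $\Gamma_0'\subseteq D$.

  Conversely, fix a coordinate $(n,p)$ and indices $i\ne j$. Take
  $a=p-i\ell_n$ and $b=p-j\ell_n$, so that~\eqref{eq_cong} holds for
  this~$n$. It fails for $n'>n$, because $|a-b|\le2\ell_n<\ell_{n'}$. It
  fails for $n'<n$, because $k_{n'}$ divides $a-b$ but does not divide
  $(j-i)\ell_{n'}$. Hence $[f_{i,a},f_{j,b}]$ has entry
  $[q_{i,n},q_{j,n}]$ in the coordinate $(n,p)$ and is trivial elsewhere.
  Since $\Gamma_0$ projects onto $Q_{m_n}$ in this coordinate, $\Gamma_0'$
  contains the corresponding copy of $Q'_{m_n}$. This proves the claim.

  The quotient $\Gamma/D$ is metabelian. By Lemma~\ref{l_perm},
  \eqref{eq_Q} and~\eqref{eq_sum},
  \[ \Lambda(\Gamma)=\Lambda(D)
     =\prod_{n=1}^\infty\Big(\frac{m_n}{m_n-2}\Big)^{k_n}=\lambda.\qedhere \]
\end{proof}

\begin{theorem}\label{th_cartan}
  For every $\lambda\in[1,\infty]$ there is a separably acting {\rm II}$_1$
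  factor~$\M$ with a Cartan masa~$\A$ such that
  \[ \Lambda(\M,\A)=\Lambda_\cb(\M)=\lambda. \]
\end{theorem}
\begin{proof}
  Apply Proposition~\ref{p_cartan} to the group given by
  Theorem~\ref{th_groups}.
\end{proof}

\begin{remark}
  The constant of the completely bounded approximation property of
  $C^*_r(\Gamma)$ is equal to $\Lambda(\Gamma)$~\cite[\S12.3]{bo}. So this
  constant also takes every value in $[1,\infty]$.
\end{remark}

Only countably many values can come from finitely presented groups, and
Corollary~\ref{c_rat} accounts for the rational ones. We do not know the
answer to the following.

\begin{question}
  Is there a finitely presented group whose Cowling--Haagerup constant is
  irrational? In particular, can this happen for a group of the
  form~\eqref{eq_hnn}?
\end{question}

\end{document}
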